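\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\setlist[enumerate]{itemsep=2pt,topsep=4pt}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\F}{\mathcal F}
\newcommand{\Z}{\mathcal Z}
\newcommand{\Q}{\mathcal Q}
\newcommand{\Sch}{\mathcal S}
\newcommand{\T}{\mathsf T}
\newcommand{\vac}{\mathbf 1}
\newcommand{\ind}{\mathrm I}
\newcommand{\dd}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\title{Reflection positivity and the Osterwalder--Schrader space\\
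of simple conformal loop ensembles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every $\kappa\in(8/3,4]$, the reflection form of the nested conformal
loop ensemble on a strip is the Shapovalov form of the Virasoro vacuum
module. The full ensemble is reflection positive exactly for
$\kappa=4m/(m+1)$, $m\geq3$, and for $\kappa=4$. Its Osterwalder--Schrader
Hilbert space is then the vacuum module, with Hamiltonian $L_0$. At these
values the whole-plane ensemble is reflection positive as well.
\end{abstract}

\section{Introduction}

When a random field or a random collection of curves is reflection
positive, the construction of Osterwalder and Schrader \cite{OS} turns it
into a quantum system. The observables of a half-space become vectors in a
Hilbert space, and translation away from the mirror becomes the semigroup
of a nonnegative Hamiltonian. For a given model one therefore asks whether
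the reflection form is positive, and which Hilbert space and Hamiltonian
it produces.

Le Jan recently settled the first question for the occupation field of the
Brownian loop soup of intensity $\alpha$ on a planar strip. Positivity
holds exactly when $2\alpha$ is an integer \cite[Theorem~6.1]{LeJan}, so it
fails throughout $0<\alpha<1/2$. For $0<\alpha\leq1/2$ the soup has a second
natural observable. The outer boundaries of its outermost clusters form the
conformal loop ensemble $\mathrm{CLE}_\kappa$ \cite{SW}, where, in the
normalization of \cite{LW,Lupu},
\begin{equation}\label{eq:c}
 c=2\alpha=\frac{(3\kappa-8)(6-\kappa)}{2\kappa},
 \qquad \tfrac83<\kappa\leq4 .
\end{equation}
Discarding the Brownian loops that touch these boundaries and repeating the
construction inside each of them gives the nested ensemble \cite{QW}. Does
this ensemble define a unitary quantum system, and which one?
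Theorem~\ref{thm:main} answers both questions. For every $\kappa$ it
identifies the reflection form, on the $\sigma$-field of all loops and arcs
in a half-strip, with the invariant form of a single Virasoro module. The
ensemble is reflection positive at the intensities
$\frac14,\frac7{20},\frac25,\ldots$ of the discrete series and at their
limit $\frac12$. There it reconstructs the vacuum sector of the
corresponding unitary conformal field theory.

These values are the ones suggested by physics. The Virasoro vacuum module
with $0<c\leq1$ is unitary exactly when $c=1$ or $c=1-6/(m(m+1))$, $m\geq3$
\cite{FQS,GKO}. The ensemble is the expected scaling limit of the critical
loop model with loop weight $n=-2\cos(4\pi/\kappa)$. At the discrete series
$n=2\cos(\pi/m)$, the lattice model has a local height representation
\cite{Pasquier} and the Temperley--Lieb trace is positive \cite{Jones}. In
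our range of $\kappa$, however, we know of convergence theorems in the
literature only for $\kappa=3$ \cite{BH} and $\kappa=4$ \cite{ADHLM}. Our
proof takes place entirely in the continuum.

Virasoro representations have long been attached to SLE martingales and
restriction measures \cite{BB,FW}. More recently they have been constructed
on functions of a single SLE loop \cite{BJ,GQW,JSW}. Doyon proposed a stress
tensor for CLE \cite{Doyon}. On the algebraic side, unitary full vertex
operator algebras give correlation functions satisfying the
Osterwalder--Schrader axioms \cite{AMT}. These works do not compute the
reflection form of the ensemble itself. For that one must show that
\emph{every} observable of a half-strip gives a vector in the Virasoro
module.

To do so we explore the loops from both ends of the strip, using the partial
explorations of Ambrosio, Miller and Yuan \cite{AMY}. Each exploration
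leaves a hull $A$, finitely many loose ends $x$, and a pattern $\beta$
linking these ends in pairs. We show that the joint law of the two
explorations has the density
\[
 e^{\alpha\Lambda(A,\rho A')}\,
 \frac{\Z_{\beta\sqcup\beta'}}{\Z_\beta\,\Z_{\beta'}}
\]
with respect to the product of their laws. Here $\Lambda$ is the mass of the
Brownian loops meeting both hulls, and $\Z$ is a Coulomb gas integral.
Without loose ends this kernel is a matrix coefficient of the vacuum module,
as in \cite{BB,Neretin}. The main point is that loose ends create no further
vectors. When two linked ends collide, the null-vector equation allows two
exponents, and the loop weight $n$ cancels one of them exactly. From this we
deduce that a linear combination of Taylor coefficients of the kernel
which vanishes on hulls vanishes on all configurations.

\subsection*{Nested loops and the main theorem}

Let $\Gamma$ be a nested $\mathrm{CLE}_\kappa$ in $S=\R\times(0,\pi)$, and
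let $\rho(t,x)=(-t,x)$. For an open set $O$, write $\Gamma|_O$ for the
collection of connected components of the sets $\gamma\cap O$,
$\gamma\in\Gamma$. Let $\F_+$ be the $\sigma$-field generated by
$\Gamma|_O$ for $O$ relatively compact in the half $\{t>0\}$. It records
every loop and arc in that half, but not how the arcs are joined through the
other half. The \emph{reflection form} is
\begin{equation}\label{eq:form}
 (F,G)=\E[F(\rho\Gamma)\,G(\Gamma)],\qquad F,G\in L^2(\F_+).
\end{equation}
It is real and symmetric, so we use real functions throughout. It satisfies
$|(F,G)|\leq\|F\|_2\|G\|_2$. The ensemble is \emph{reflection positive} if
$(F,F)\geq0$ for all $F$. In that case the \emph{Osterwalder--Schrader space}
is the completion of $L^2(\F_+)$, modulo null vectors, for this form. Let
$\tau_t$ translate an observable a distance $t\geq0$ into the positive half.
Then $(\tau_tF,G)=(F,\tau_tG)$.

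Let $V=\bigoplus_{k\geq0}V_k$ be the irreducible real Virasoro module with
central charge $c$ and highest weight $0$, where $L_0=k$ on $V_k$. It is
generated by a vector $\vac$ with $L_j\vac=0$ for $j\geq-1$. Its Shapovalov
form is determined by $\langle\vac,\vac\rangle=1$ and
$\langle L_ju,v\rangle=\langle u,L_{-j}v\rangle$. The spaces $V_k$ are finite
dimensional and mutually orthogonal, the form is nondegenerate on each of
them, and $V_1=0$.

\begin{theorem}\label{thm:main}
Let $\kappa\in(8/3,4]$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item There are a dense subspace $\mathcal D\subset L^2(\F_+)$, stable under
the translations $\tau_t$, and surjective linear maps
$\Psi_k:\mathcal D\to V_k$ such that
\begin{equation}\label{eq:main}
 (F,\tau_tG)=\sum_{k\geq0}e^{-kt}\,\langle\Psi_kF,\Psi_kG\rangle
 \qquad(F,G\in\mathcal D,\ t\geq0).
\end{equation}
The series converges absolutely.
\item The ensemble is reflection positive if and only if $\kappa=4$ or
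$\kappa=4m/(m+1)$ for an integer $m\geq3$. Equivalently,
\[
 \alpha\in\Big\{\frac12-\frac3{m(m+1)}:m\geq3\Big\}\cup\Big\{\frac12\Big\}.
\]
\item At these values $\sum_k\Psi_k$ extends to an isometry from the
Osterwalder--Schrader space onto the Hilbert completion of $V$, and carries
$\tau_t$ to $e^{-tL_0}$. Moreover, for all $F,G\in L^2(\F_+)$,
\begin{equation}\label{eq:gap}
 \big|\operatorname{Cov}\big(F(\rho\Gamma),\tau_tG(\Gamma)\big)\big|
 \leq e^{-2t}\sqrt{\operatorname{Var}F\,\operatorname{Var}G}.
\end{equation}
\end{enumerate}
\end{theorem}

A single loop crosses a portion of the strip of length $t$ with probability
at least $e^{-(8/\kappa-1+o(1))t}$ \cite{SW}, and $8/\kappa-1<2$. The theorem
shows that these long loops cancel from the correlations of local
observables. Other symmetric domains and the whole plane are treated in
Section~\ref{sec:domains}.

\section{Partial explorations and the reflection kernel}\label{sec:kernel}

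The law of the ensemble is invariant under conformal and anticonformal maps.
We identify $S$ with the upper half-plane $\HH$ by $(t,x)\mapsto e^{-t+ix}$.
The positive half becomes $\HH\cap\{|z|<1\}$, the reflection becomes
$\rho(z)=1/\bar z$, and translation by $t$ becomes multiplication by $e^{-t}$.
Put
\[
 h=\frac{6-\kappa}{2\kappa},\qquad n=-2\cos(4\pi/\kappa)\in(0,2].
\]
Write $\mu_D$ for the Brownian loop measure in $D$ and $\Lambda_D(A,B)$ for
the $\mu_D$-mass of the loops meeting both $A$ and $B$. We omit the subscript
when $D=\HH$.

\subsection{Multiple chords}

Let $D$ be simply connected, with $2N$ marked prime ends and a local boundary
coordinate at each. For a pair $e=\{x,y\}$ of marked points let $Q^D_e$ be
the law of chordal $\mathrm{SLE}_\kappa$ between them, multiplied by
\[
 |\varphi'(x)\varphi'(y)|^h\,|\varphi(x)-\varphi(y)|^{-2h}.
\]
Here $\varphi:D\to\HH$ is conformal, and derivatives are taken in the local
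coordinates. A \emph{pattern} is a noncrossing pairing of the marked points.
For a pattern $\sigma$ define a measure on families
$\eta=(\eta_e)_{e\in\sigma}$ of chords by
\[
 Q^D_\sigma=\ind\{\text{the $\eta_e$ are disjoint}\}\,
 \exp\Big(\alpha\!\int\big(\#\{e:\gamma\cap\eta_e\neq\emptyset\}-1\big)^+
 \mu_D(\dd\gamma)\Big)\bigotimes_{e\in\sigma}Q^D_e ,
\]
where $\ind$ denotes an indicator. This is the multiple SLE measure of
\cite{KL,Lawler,PW}. Its total mass is finite and positive, and is the pure
partition function of $\sigma$ \cite{PW}. If $D'\subset D$ is simply
connected and agrees with $D$ near the marked points, then
\begin{align}
 Q^{D'}_\sigma&=\ind\{\eta\subset D'\}\,
   e^{\alpha\Lambda_D(\eta,D\setminus D')}\,Q^D_\sigma,\label{eq:restrict}\\
 Q^D_{\sigma\sqcup\sigma'}&=\ind\{\eta\cap\eta'=\emptyset\}\,
   e^{\alpha\Lambda_D(\eta,\eta')}\,Q^D_\sigma\otimes Q^D_{\sigma'}.
   \label{eq:product}
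\end{align}
The first identity follows from the one-curve restriction formula
\cite{LSW,Lawler}, and the second from the definition.

Draw a pattern $\beta$ outside $D$ and a pattern $\sigma$ inside, and let
$\ell(\beta,\sigma)$ be the number of loops they form. Set
\begin{equation}\label{eq:Z}
 \Q^D_\beta=\sum_\sigma n^{\ell(\beta,\sigma)}Q^D_\sigma,
 \qquad \Z^D_\beta=\text{total mass of }\Q^D_\beta .
\end{equation}
For $D=\HH$ with marked points $x_1<\dots<x_{2N}$ we write $\Z_\beta(x)$.
When $N=0$ the mass is $1$.

We use the following results of \cite{AMY}. Let $U\subset U'$ be simply
connected subdomains of $\HH$, with $U$ and $\HH\setminus U'$ at positive
spherical distance. Reveal the maximal segments of loops of $\Gamma$ that meet
$\HH\setminus U'$ and avoid $U$; these include complete loops. Let $D$ be the
unexplored component containing $U$. The incomplete segments end at finitely
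many prime ends of $D$ and link them by an exterior pattern $\beta$. By
\cite[Theorem~1.11]{AMY}, the conditional law of the chords that complete
these segments is the multichordal law associated with $(D,\beta)$.

For one chord this law is $\mathrm{SLE}_\kappa$. For two chords it is
$\Q^D_\beta/\Z^D_\beta$, by the connection probability of Miller and Werner
\cite{MW}; see \cite[(1.1)]{AMY}. In general it is the unique law invariant
under the following operations \cite[Definitions~1.4 and~1.5,
Theorem~1.6(i)]{AMY}. Fix four marked points. If they are the ends of two
chords lying in the same component of the complement of the other chords,
resample these two chords from the two-chord law for that component and the
induced exterior pattern.

The next formula is conjectured in \cite{AMY,FLPW}. For $\kappa\leq4$ it can
be checked directly from this characterization.

\begin{lemma}\label{lem:chords}
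For every $N$, the multichordal law is $\Q^D_\beta/\Z^D_\beta$.
\end{lemma}

\begin{proof}
Fix four points, and let the other chords $\eta^0$ have pattern $\sigma^0$.
Suppose that the four points lie on one component $D'$ of
$D\setminus\eta^0$. For either noncrossing pairing $\sigma^1$ of the four
points, \eqref{eq:restrict} and \eqref{eq:product} give
\[
 Q^D_{\sigma^0\sqcup\sigma^1}(\dd\eta^0,\dd\eta^1)
 =Q^D_{\sigma^0}(\dd\eta^0)\,Q^{D'}_{\sigma^1}(\dd\eta^1).
\]
If $\beta^1$ is the induced exterior pattern, then
$\ell(\beta,\sigma^0\sqcup\sigma^1)-\ell(\beta^1,\sigma^1)$ does not depend on
$\sigma^1$. Under $\Q^D_\beta$, the conditional law of $\eta^1$ given $\eta^0$
is therefore $\Q^{D'}_{\beta^1}/\Z^{D'}_{\beta^1}$. This is the required
invariance.
\end{proof}

\subsection{States and explorations}

A \emph{hull} is a bounded, relatively closed set $A\subset\HH$ with simply
connected complement. Let $g_A:\HH\setminus A\to\HH$ be the conformal map with
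$g_A(z)=z+O(1/z)$ at infinity, extended by reflection. A hull is
\emph{smooth} if it is the closed region cut off from infinity by a smooth
crosscut. Every hull is a decreasing limit of smooth hulls: take the preimages
under $g_A$ of crosscuts shrinking to a suitable real interval.

A \emph{state} is a triple $X=(A,x,\beta)$, where $A$ is a hull,
$x=(x_1<\dots<x_{2N})$ are real numbers, and $\beta$ is a pattern on them. The
marked prime ends are $g_A^{-1}(x_i)$, with local coordinate $g_A$. We regard
hulls as states with $N=0$. Put $\Z(X)=\Z_\beta(x)$ and $sX=(sA,sx,\beta)$ for
$s>0$. The state has \emph{radius at most $r$} if $A\subset\{|z|\leq r\}$ and
no $x_i$ belongs to $g_A(\{|z|>r\})$.

Let $X$ and $X'$ have radii at most $r$ and $r'$, with $rr'<1$. The domain
$\Omega=\HH\setminus(A\cup\rho A')$ carries the marked points of $X$ and the
reflected marked points of $X'$, with coordinates $g_A$ and
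$g_{A'}\circ\rho$. Define the symmetric kernel
\begin{equation}\label{eq:M}
 M(X,X')=e^{\alpha\Lambda(A,\rho A')}\,\Z^\Omega_{\beta\sqcup\beta'} .
\end{equation}

Let $K$ be a smooth hull whose closure lies in $\{|z|<r\}$, where $r<1$. The
\emph{exploration} $\xi$ associated with $(K,r)$ is the collection of maximal
segments of loops that meet $K$ and stay in $\{|z|\leq r\}$. It is
$\F_+$-measurable. It determines a state $X=(A,x,\beta)$ of radius at most
$r$, where $\HH\setminus A$ is the unexplored component containing
$\HH\cap\{|z|>r\}$.

We also write $Y$ for the collection of complete loops meeting $K$. Let $K^*$
be the hull generated by $K$ and $Y$, that is, the complement of the unbounded
component of their complement. The collection $Y$ carries the same information
as $\xi$ together with its completing chords $\eta$, and $K^*$ is also the hull
generated by $A\cup\eta$.

The following is a standard consequence of the loop-soup construction; compare
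\cite{SW,KW}. We write $\PP_D$ for the law of the ensemble in $D$.

\begin{lemma}\label{lem:soup}
Let $B\subset\HH$ be relatively closed and at positive spherical distance from
$K$, with $\HH\setminus B$ simply connected. Then
\[
 \ind\{K^*\cap B=\emptyset\}\,\PP_\HH(\dd Y)
 =e^{-\alpha\Lambda(K^*,B)}\,\PP_{\HH\setminus B}(\dd Y).
\]
In particular $\PP_\HH(K^*\cap B=\emptyset)>0$.
\end{lemma}

\begin{proof}
Split the soup in $\HH$ into the soup in $\HH\setminus B$ and the independent
collection of Brownian loops meeting $B$. Let $K_0^*$ be the hull constructed
from the first. The CLE loops are disjoint, avoid the boundary, and only
finitely many have spherical diameter above a given size. Hence $K_0^*$ is at
positive distance from $B$, and $\Lambda(K_0^*,B)<\infty$.

If no loop of the second collection meets $K_0^*$, adding this collection does
not change the outermost cluster boundaries meeting $K$. This event has
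conditional probability $e^{-\alpha\Lambda(K_0^*,B)}$. Suppose instead that
such a loop meets $K_0^*$. Then it meets $K$ or the closure of one of the
corresponding clusters. In the latter case it almost surely meets the cluster
itself, since Brownian motion makes arbitrarily small circuits around a
hitting point. In both cases $K^*$ reaches $B$.

This proves the identity for outermost loops. The other loops of $Y$ lie
inside them and have the same conditional law on both sides.
\end{proof}

\subsection{The factorization}

\begin{proposition}\label{prop:factor}
Let $\xi$ be an exploration of $\Gamma$ and $\xi'$ an exploration of
$\rho\Gamma$, with laws $\nu,\nu'$ and states $X,X'$. Their joint law is
\begin{equation}\label{eq:factor}
 \PP(\dd\xi,\dd\xi')=\frac{M(X,X')}{\Z(X)\Z(X')}\,\nu(\dd\xi)\,\nu'(\dd\xi').
\end{equation}
\end{proposition}

\begin{proof}
Let $(K,r)$ and $(K',r')$ define the explorations. Put $B=\rho A'$, and let
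$\eta'$ be the chords completing $\rho\xi'$. Let $E$ be the event that no loop
meets both $K$ and $\rho K'$. We compute the law of $(\xi,\xi',\eta,\eta')$ on
$E$ in two ways.

The pair $(\xi,\rho\xi')$ is the partial exploration with
$U=\HH\cap\{r<|z|<1/r'\}$ and $U'=\HH\setminus(K\cup\rho K')$. Its unexplored
domain is $\Omega$ and its exterior pattern is $\beta\sqcup\beta'$. The event
$E$ occurs exactly when no chord joins a point of $X$ to a point of $X'$. By
Lemma~\ref{lem:chords} the law on $E$ is
\begin{equation}\label{eq:first}
 \PP(\dd\xi,\dd\xi')\,\frac{q(\dd\eta,\dd\eta')}{\Z^\Omega_{\beta\sqcup\beta'}},
 \qquad
 q=\sum_{\sigma,\sigma'}n^{\ell(\beta,\sigma)+\ell(\beta',\sigma')}
   Q^\Omega_{\sigma\sqcup\sigma'} .
\end{equation}

On the other hand, $E=\{K\cap\rho K'^*=\emptyset\}$. Given $Y'$, the loops in
$\HH\setminus\rho K'^*$ form a nested ensemble in that domain, by the
restriction property of CLE \cite{SW}. Lemma~\ref{lem:soup} therefore gives
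\[
 \ind_E\,\PP(\dd Y,\dd Y')=\ind\{K^*\cap\rho K'^*=\emptyset\}\,
   e^{\alpha\Lambda(K^*,\rho K'^*)}\,\PP(\dd Y)\,\PP(\dd Y').
\]
The sets $A\cup\eta$ and $B\cup\eta'$ are attached to disjoint boundary arcs.
Filling them in changes neither their disjointness nor the Brownian loops that
meet both. Let $J$ be the indicator that they are disjoint. Applying
Lemma~\ref{lem:chords} to each exploration separately, the law on $E$ is
\begin{equation}\label{eq:second}
 \nu(\dd\xi)\,\nu'(\dd\xi')\,J\,e^{\alpha\Lambda(A\cup\eta,B\cup\eta')}\,
 \frac{\Q^{\HH\setminus A}_\beta(\dd\eta)}{\Z(X)}\,
 \frac{\Q^{\HH\setminus B}_{\beta'}(\dd\eta')}{\Z(X')} .
\end{equation}
Sorting Brownian loops according to whether they meet $A$ and $B$ gives
\[
 \Lambda(A\cup\eta,B\cup\eta')=\Lambda(A,B)+\Lambda_{\HH\setminus A}(\eta,B)
 +\Lambda_{\HH\setminus B}(A,\eta')+\Lambda_\Omega(\eta,\eta').
\]
By \eqref{eq:restrict} and \eqref{eq:product}, the measure \eqref{eq:second} is
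thus
\[
 \nu(\dd\xi)\,\nu'(\dd\xi')\,
 \frac{e^{\alpha\Lambda(A,B)}}{\Z(X)\Z(X')}\,q(\dd\eta,\dd\eta').
\]
For every pair of states the total mass of $q$ is finite and strictly
positive. Comparison with \eqref{eq:first} proves \eqref{eq:factor}.
\end{proof}

\section{Analytic continuation of the kernel}\label{sec:analytic}

\subsection{The Coulomb gas integral}

We take the following facts from Feng, Liu, Peltola and Wu
\cite[Section~1]{FLPW}. For $8/3<\kappa<4$, the combination \eqref{eq:Z} of
pure partition functions is
\begin{equation}\label{eq:coulomb}
 \Z_\beta(x)=C_\beta(\kappa)\oint\!\cdots\!\oint
 \prod_{i<j}(x_j-x_i)^{2/\kappa}\prod_{a<b}(u_b-u_a)^{8/\kappa}
 \prod_{a,i}(u_a-x_i)^{-4/\kappa}\,\dd u_1\cdots\dd u_N .
\end{equation}
The variable $u_a$ runs over a Pochhammer contour around the two ends of the
$a$th link of $\beta$. These contours follow disjoint arcs in the upper
half-plane, and $C_\beta$ is meromorphic in $\kappa$. The function $\Z_\beta$
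is continuous in $\kappa$ at $4$. For $8/3<\kappa\leq4$ it satisfies
$\mathcal B_i\Z_\beta=0$ for every $i$, where
\begin{equation}\label{eq:bpz}
 \mathcal B_i=\frac\kappa2\,\partial_i^2+\sum_{j\neq i}
 \Big(\frac2{x_j-x_i}\,\partial_j-\frac{2h}{(x_j-x_i)^2}\Big).
\end{equation}
If $\{j,j+1\}\in\beta$ and $\eps=x_{j+1}-x_j\to0$, then
$\eps^{2h}\Z_\beta\to n\Z_{\hat\beta}$, where $\hat\beta$ is obtained by
deleting that link.

We record how $\mathcal B_{j+1}$ acts near such a collision. Use $\eps$ and
$\hat x=(x_i)_{i\neq j+1}$ as variables. Since $-2h=1-6/\kappa$, direct
substitution gives, for smooth $u$,
\begin{equation}\label{eq:indicial}
 \mathcal B_{j+1}\big(\eps^{p-2h}u(\hat x)\big)
 =\frac\kappa2\,p\Big(p+1-\frac8\kappa\Big)\eps^{p-2h-2}u
  -2\eps^{p-2h-1}\partial_ju+O(\eps^{p-2h}).
\end{equation}

\begin{lemma}\label{lem:coulomb}
Let $8/3<\kappa\leq4$.
\begin{enumerate}[label=\textup{(\alph*)}]
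\item The function $\Z_\beta$ continues analytically along every path of
configurations of distinct complex points.
\item Let $I$ be a set of $2p$ consecutive indices which is a union of links,
and put $x_i=x_*+sy_i$ for $i\in I$. Then $s^{2ph}\Z_\beta$ extends
analytically across $s=0$, jointly in all the variables. If
$\{j,j+1\}\subset I$ is a link, then $s^{2ph}(y_{j+1}-y_j)^{2h}\Z_\beta$ extends
in the same way across $s=y_{j+1}-y_j=0$.
\item For a link $\{j,j+1\}$ and $\eps=x_{j+1}-x_j$, we have
$\eps^{2h}\Z_\beta=n\Z_{\hat\beta}+O(\eps^2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
First let $\kappa<4$. Moving the contours by an isotopy proves (a). For (b),
substitute $u_a=x_*+su_a'$ in the $p$ integrals belonging to $I$. The other
contours stay away from $x_*$. The factors involving only rescaled variables,
together with the Jacobian, give $s$ to the power
\[
 \frac2\kappa\,p(2p-1)+\frac4\kappa\,p(p-1)-\frac8\kappa\,p^2+p=-2ph .
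\]
All remaining factors are analytic at $s=0$. For the second assertion, make
the further substitution $u_a'=y_j+(y_{j+1}-y_j)u_a''$ in the integral
belonging to $\{j,j+1\}$.

By (b) with $p=1$, we have $\eps^{2h}\Z_\beta=\sum_{p\geq0}z_p(\hat x)\eps^p$.
The coefficient $z_0=n\Z_{\hat\beta}$ does not depend on $x_j$. Hence
\eqref{eq:indicial} gives $(\kappa-4)z_1=2\partial_jz_0=0$, which proves (c).

Each of the continuations just constructed is meromorphic in $\kappa$ near
$4$. By continuity of $\Z_\beta$ in $\kappa$, its polar part vanishes on real
increasing configurations, and hence identically. Cauchy's formula on a small
circle around $\kappa=4$ gives all three assertions at that value.
\end{proof}

\subsection{Sewing two states}

For a hull $A$ put $\check g_A(z)=1/g_A(1/z)$. If $A'$ has radius at most
$r'$, then $\check g_{A'}$ is holomorphic and univalent on $\{|z|<1/r'\}$, and
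it maps $\HH\setminus\rho A'$ onto $\HH$. Given two states, set
\[
 \psi=g_{\check g_{A'}(A)},\qquad
 \phi=\psi\circ\check g_{A'}\circ g_A^{-1},\qquad \chi(y)=\psi(1/y).
\]
The map $\psi\circ\check g_{A'}$ uniformizes $\Omega$, so
\begin{equation}\label{eq:Mexplicit}
 M(X,X')=e^{\alpha\Lambda(A,\rho A')}\prod_i\phi'(x_i)^h
 \prod_j|\chi'(x_j')|^h\;\Z_{\beta\sqcup\beta'}\big(\phi(x),\chi(x')\big).
\end{equation}
A marked point at infinity is dealt with by M\"obius covariance.

Suppose that $A$ grows by the Loewner equation
$\partial_tg=2/(g-W_t)$. Write $\Sch$ for the Schwarzian derivative. The
formulas of \cite[Sections~5 and~7]{LSW} and \cite{LW} read
\begin{equation}\label{eq:loewner}
\begin{gathered}
 \partial_t\Lambda(A,\rho A')=-\tfrac13\Sch\phi(W_t),\qquad
 \partial_t\psi=\frac{2\phi'(W_t)^2}{\psi-\phi(W_t)},\qquad
 \partial_t\phi=-2\,\delta_{W_t}\phi,\\
 \delta_w\phi(z)=\frac{\phi'(z)}{z-w}-\frac{\phi'(w)^2}{\phi(z)-\phi(w)} .
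\end{gathered}
\end{equation}
Let $A^{t,w}$ be obtained from $A$ by running this equation for time $t$ with
the constant driving function $w$. Thus
$g_{A^{t,w}}=w+\sqrt{(g_A-w)^2+4t}$.

For $0<s<1/(rr')$ define
\[
 M_s(X,X')=s^{2Nh}M(sX,X'),
\]
where $N$ is the number of links of $X$. Since $\rho(sz)=\rho(z)/s$, scaling
the domain $\Omega$ shows that $M_s$ is symmetric in $X$ and $X'$. Call a
family of states \emph{bounded} if the number of marked points is bounded and
the gaps $x_{i+1}-x_i$ are bounded below.

\begin{lemma}\label{lem:sewing}
Let $X$ and $X'$ have radii at most $r$ and $r'$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item The function $s\mapsto M_s(X,X')$ extends holomorphically to
$|s|<1/(rr')$. On each smaller disc it is bounded uniformly over bounded
families of such states.
\item Near $s=t=0$, the function $M_s((A^{t,w},x,\beta),X')$ is jointly
analytic in $(s,t,w,x)$.
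\item If $\{j,j+1\}\in\beta$ and $\eps=x_{j+1}-x_j$, its product with
$\eps^{2h}$ is jointly analytic across $\eps=0$ as well, and
\[
 \eps^{2h}M_s(X,X')=nM_s(\hat X,X')+O(\eps^2),
\]
where $\hat X$ is obtained by deleting the link and its two points.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $R<1/(rr')$ and $Rr<R_1<R_2<1/r'$. For complex $s$ with $|s|\leq R$ put
$f_s(z)=sg_A(z/s)$, with $f_0(z)=z$. This function is jointly holomorphic, and
univalent in $|z|>|s|r$. Glue the two discs
\[
 \hat\C\setminus f_s(\{|z|\geq R_2\}),\qquad
 \hat\C\setminus\check g_{A'}(\{|z|\leq R_1\})
\]
by identifying $f_s(z)$ with $\check g_{A'}(z)$ for $R_1<|z|<R_2$. The result
is a holomorphic family of Riemann spheres, and such a family is locally
holomorphically trivial \cite{FG}. Its uniformization is therefore given by
univalent maps $\phi_s,\psi_s$ on the two discs, jointly holomorphic in $s$
and their argument, with
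\[
 \phi_s\circ f_s=\psi_s\circ\check g_{A'},\qquad \psi_s(u)=u+O(1/u).
\]
By uniqueness, for $s>0$ these are the maps $\phi,\psi$ associated with $sA$.
At $s=0$ we have $\phi_0=\check g_{A'}$ and $\psi_0(u)=u$.

Consider \eqref{eq:Mexplicit} for $sX$, multiplied by $s^{2Nh}$, and leave out
the loop factor for the moment. For $s\neq0$ the points $\phi_s(sx_i)$ and
$\psi_s(1/x_j')$ are distinct, and the derivative factors do not vanish. By
Lemma~\ref{lem:coulomb}(a) the expression continues along every path in the
punctured disc. Near the origin,
\[
 \phi_s(sx_i)=\phi_s(0)+sy_i(s),\qquad y_i\text{ holomorphic},\qquad
 y_i(0)=x_i .
\]
Lemma~\ref{lem:coulomb}(b) shows that the expression is holomorphic there. It
consequently has no monodromy and is holomorphic on the whole disc.

The maps $\psi_s$ form a normal family by their normalization, and so do the
$\phi_s$ by the maximum principle. By uniqueness they depend continuously on
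$(s,g_A,g_{A'})$ for local uniform convergence. The continued expression is
then continuous in $(g_A,g_{A'},x,x')$, uniformly on $|s|=R$. For bounded
families these data lie in a compact set, so the expression is uniformly
bounded on $|s|\leq R$.

For the loop factor, suppose first that $A$ is smooth. It is then the hull at
some time $t_*\leq r^2/2$ of a Loewner chain $(A_t)$ with continuous driving
function. By \eqref{eq:loewner},
\begin{equation}\label{eq:loopintegral}
 \Lambda(sA,\rho A')=-\frac{s^2}3\int_0^{t_*}\Sch\phi_{s,t}(sW_t)\,\dd t ,
\end{equation}
where $\phi_{s,t}$ is the map $\phi_s$ for $A_t$. The right side is
holomorphic in $s$. By Koebe's theorem, $\phi_{s,t}$ is univalent on a disc
around $sW_t$ whose radius is bounded below in terms of $Rr$ and $R_2$. Its
Schwarzian at $sW_t$ is therefore uniformly bounded. For general $A$, take
smooth hulls decreasing to $A$. The loop masses converge for $s>0$, and
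Vitali's theorem gives a holomorphic extension with the same bound. This
proves (a).

For (b), enlarge $r$ and note that $f_s$ depends holomorphically on $(t,w)$.
The same construction applies with these additional parameters. The loop term
changes by an integral of the form \eqref{eq:loopintegral} with constant
driving function, which is analytic in $(s,t,w)$. Finally, (c) follows from
Lemma~\ref{lem:coulomb}(b,c) and
\[
 \frac{\phi'(a)\phi'(b)(b-a)^2}{(\phi(b)-\phi(a))^2}=1+O\big((b-a)^2\big).
 \qedhere
\]
\end{proof}

We write
\begin{equation}\label{eq:taylor}
 M_s(X,X')=\sum_{k\geq0}s^kM^{(k)}(X,X').
\end{equation}
The coefficients are real symmetric kernels. They are defined on all states,
without any restriction on the radius.

\section{Hulls and the vacuum module}\label{sec:hulls}

The next identity is essentially the Virasoro Wick formula of Bauer and
Bernard \cite{BB}. See also \cite{FW}, and \cite{Neretin} for related kernels
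on univalent functions. We give a proof at the level of formal series, which
is all that we need.

\begin{lemma}\label{lem:hulls}
There are vectors $v_k(A)\in V_k$, polynomial in the Laurent coefficients of
$g_A$, such that for all hulls $A,A'$,
\begin{equation}\label{eq:hullkernel}
 M^{(k)}(A,A')=\langle v_k(A),v_k(A')\rangle .
\end{equation}
As $A$ ranges over smooth hulls of radius less than one, they span $V_k$.
\end{lemma}

\begin{proof}
For a formal Laurent series $a(z)=\sum_ja_jz^{j+1}$ put
$L(a)=\sum_ja_jL_j$. A formal series $\phi(z)=z+O(z^2)$ can be written uniquely
as $\exp(a(z)\partial_z)z$ with $a(z)=O(z^2)$. Put $R(\phi)=\exp L(a)$, which
is a finite sum on each vector of $V$. Exponentiating the Virasoro relations
gives the standard change-of-coordinate rules \cite{Huang}
\begin{equation}\label{eq:coordinate}
\begin{gathered}
 R(\phi_1\circ\phi_2)=R(\phi_1)R(\phi_2),\\
 R(\phi)L(a)R(\phi)^{-1}=L(\phi_*a)
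   +\frac c{12}\operatorname{Res}_0(a\,\Sch\phi),
 \qquad(\phi_*a)\circ\phi=\phi'a .
\end{gathered}
\end{equation}
Define $\omega_\phi(u)=\langle\vac,R(\phi)u\rangle$ for $u\in V$. For a general
germ with $\phi'(0)\neq0$, use the normalized germ $(\phi-\phi(0))/\phi'(0)$.
If $\phi$ is normalized and $b$ is a power series, the derivative of
$\omega_\phi(u)$ in the direction $b\circ\phi$ is
$\langle\vac,L(b)R(\phi)u\rangle$. Indeed, the constant and linear terms of $b$
contribute to neither expression, and for the other terms this follows from
the group law.

Put $\T(w)=\sum_{j\geq2}w^{j-2}L_{-j}$. This is $L(a)$ for $a(z)=1/(z-w)$,
expanded in powers of $w$. For this $a$ and normalized $\phi$,
\[
 (\phi_*a)(\zeta)=\frac{\phi'(w)^2}{\zeta-\phi(w)}+b(\zeta),\qquad
 b\circ\phi=\delta_w\phi,\qquad
 \operatorname{Res}_0(a\,\Sch\phi)=\Sch\phi(w).
\]
The first term of $\phi_*a$ involves only $L_{-j}$ with $j\geq2$, and these
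are annihilated by $\langle\vac,\cdot\rangle$. Thus \eqref{eq:coordinate} gives
\begin{equation}\label{eq:ward}
 \omega_\phi(\T(w)u)
 =\frac{\dd}{\dd\lambda}\Big|_{\lambda=0}\omega_{\phi+\lambda\delta_w\phi}(u)
  +\frac c{12}\,\Sch\phi(w)\,\omega_\phi(u)
\end{equation}
as power series in $w$. Both sides are unchanged when $\phi$ is followed by an
affine map, so the identity holds for all germs.

Define the formal sum $v(A)=\sum_kv_k(A)$ by
$\langle v(A),u\rangle=\omega_{\check g_A}(u)$. Equivalently,
$v(A)=R(\check g_A)^*\vac$, where $L_j^*=L_{-j}$. Its components are polynomial
in the coefficients of $g_A$, and $v_k(sA)=s^kv_k(A)$.

Let $A=A_{t_*}$ be generated by a Loewner chain, and let $B_t$ be the hull with
$g_A=g_{B_t}\circ g_{A_t}$. The Loewner equation gives
\[
 \partial_t\check g_{A_t}=-2\sum_{j\geq2}W_t^{j-2}\check g_{A_t}^{\,j+1},
 \qquad
 \partial_tR(\check g_{A_t})=-2\,\T(W_t)^*R(\check g_{A_t}).
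\]
Since $R(\check g_A)=R(\check g_{B_t})R(\check g_{A_t})$ is constant in $t$, the
formal series $u_t=v(sB_t)$ in $s$ satisfies
$\partial_tu_t=2s^2\,\T(sW_t)u_t$. Consider
\[
 H_t=e^{\alpha\Lambda(sA_t,\rho A')}\,\omega_{\phi_{s,t}}(u_t)
\]
as a formal series in $s$. Each of its coefficients involves finitely many
levels of $V$. By \eqref{eq:loewner} and \eqref{eq:ward}, its derivative in $t$
is $s^2e^{\alpha\Lambda}$ times
\[
 -\frac c6\,\Sch\phi\;\omega(u_t)
 -2\Big(\omega(\T u_t)-\frac c{12}\,\Sch\phi\;\omega(u_t)\Big)
 +2\,\omega(\T u_t)=0 ,
\]
where $\Sch\phi$ and $\T$ are evaluated at $sW_t$. Now
$H_0=\sum_ks^k\langle v_k(A'),v_k(A)\rangle$ and
$H_{t_*}=e^{\alpha\Lambda(sA,\rho A')}=M_s(A,A')$. This proves
\eqref{eq:hullkernel} for smooth $A$. The approximation used in
Lemma~\ref{lem:sewing} extends it to all hulls.

A driving function equal successively to $w_1,\dots,w_p$ for times
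$t_1,\dots,t_p$ produces a hull with
\[
 v(A)=e^{-2t_1\T(w_1)}\cdots e^{-2t_p\T(w_p)}\vac .
\]
Suppose that a linear functional on $V_k$ annihilates $v_k(A)$ for all smooth
hulls of radius less than one. By approximation it annihilates the level-$k$
components of these vectors for small $t_i\geq0$ and small $w_i$. Differentiate
in the $t_i$ at zero and expand in the $w_i$. The functional then annihilates
every $L_{-j_1}\cdots L_{-j_p}\vac$ of level $k$ with all $j_i\geq2$. These
vectors span $V_k$.
\end{proof}

\section{The null-vector criterion}\label{sec:null}

We now extend \eqref{eq:hullkernel} to arbitrary states. For a function $u$ of
a state put
\[
 \mathcal V_iu(A,x,\beta)=\frac{\dd}{\dd t}\Big|_{t=0}u(A^{t,x_i},x,\beta).
\]
The coordinates $x$ are held fixed in this derivative.

\begin{lemma}\label{lem:null}
For every state $X'$, every $k$ and every marked point $x_i$,
\[
 (\mathcal V_i+\mathcal B_i)\,M^{(k)}(\,\cdot\,,X')=0 .
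\]
\end{lemma}

\begin{proof}
We apply the operator to \eqref{eq:Mexplicit}. By continuity we may assume
that all $x_j'\neq0$. Put $w=x_i$. Letting $z\to w$ in \eqref{eq:loewner} gives
\[
 \partial_t\phi(w)=-3\phi''(w),\qquad
 \partial_t\phi'(w)=\frac{\phi''(w)^2}{2\phi'(w)}-\frac43\,\phi'''(w).
\]
Since $\kappa(2h+1)=6$ and $c=h(3\kappa-8)$, it follows that for any smooth
function $f$ not depending on $t$,
\[
 \Big(\partial_t+\frac\kappa2\,\partial_w^2\Big)\big[\phi'(w)^hf(\phi(w))\big]
 =\phi'(w)^h\Big[\frac\kappa2\,\phi'(w)^2f''(\phi(w))
   +\frac c6\,\Sch\phi(w)\,f(\phi(w))\Big].
\]
The Schwarzian term cancels the derivative of the loop factor, because
$\alpha\,\partial_t\Lambda=-\frac c6\Sch\phi(w)$.

For $j\neq i$, the operator $\partial_t+2(x_j-w)^{-1}\partial_j$ sends
$\phi(x_j)$ and $\log\phi'(x_j)$ respectively to
\[
 \frac{2\phi'(w)^2}{\phi(x_j)-\phi(w)},\qquad
 \frac2{(x_j-w)^2}-\frac{2\phi'(w)^2}{(\phi(x_j)-\phi(w))^2}.
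\]
After multiplication by $h$, the term $2/(x_j-w)^2$ cancels the corresponding
potential term of $\mathcal B_i$. Likewise $\partial_t$ sends $\chi(x_j')$ and
$\log|\chi'(x_j')|$ to
\[
 \frac{2\phi'(w)^2}{\chi(x_j')-\phi(w)},\qquad
 -\frac{2\phi'(w)^2}{(\chi(x_j')-\phi(w))^2}.
\]
What remains is a multiple of $\mathcal B_i\Z_{\beta\sqcup\beta'}$, evaluated
at $(\phi(x),\chi(x'))$, and this vanishes.

The operator $\mathcal V_i+\mathcal B_i$ is homogeneous under $X\mapsto sX$, so
it annihilates $M_s(\cdot,X')$ for all small $s>0$. Lemma~\ref{lem:sewing}(b)
allows us to take Taylor coefficients in $s$.
\end{proof}

The induction below is a Frobenius argument of the kind used in the study of
fusion; compare \cite{Dubedat,FLPW}.

\begin{lemma}\label{lem:vanish}
Let $u=\sum_lb_lM^{(k)}(\cdot,X_l)$ be a finite linear combination. If $u$
vanishes on all hulls, it vanishes on all states.
\end{lemma}

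\begin{proof}
Let $N\geq1$, and suppose that $u$ vanishes on all states with $N-1$ links. A
pattern $\beta$ with $N$ links contains a link $\{j,j+1\}$. By
Lemma~\ref{lem:sewing}(c), for small $\eps=x_{j+1}-x_j$ there is a convergent
expansion
\[
 u(A,x,\beta)=\eps^{-2h}\sum_{p\geq0}u_p(A,\hat x)\,\eps^p ,
\]
in which $u_0=n\,u(\hat X)=0$ and $u_1=0$.

Let $p\geq2$, and suppose that $u_0,\dots,u_{p-1}$ vanish for all $A$ and
$\hat x$. In particular they vanish for all the hulls $A^{t,w}$. Joint
analyticity then gives $\mathcal V_{j+1}u=O(\eps^{p-2h})$. By
Lemma~\ref{lem:null} and \eqref{eq:indicial}, the coefficient of
$\eps^{p-2h-2}$ in the equation for $u$ is
\[
 \frac\kappa2\,p\Big(p+1-\frac8\kappa\Big)u_p=0 .
\]
Since $p\geq2$ and $\kappa>8/3$, this forces $u_p=0$.

Hence $u(A,\cdot,\beta)$ vanishes near the collision. It is real analytic on
the connected set $\{x_1<\dots<x_{2N}\}$, so it vanishes there identically.
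Induction on $N$ completes the proof.
\end{proof}

\begin{proposition}\label{prop:vectors}
For every state $X$ there is a unique $v_k(X)\in V_k$, extending the definition
for hulls, such that
\begin{equation}\label{eq:statekernel}
 M^{(k)}(X,X')=\langle v_k(X),v_k(X')\rangle
\end{equation}
for all states $X,X'$. Moreover $v_0(X)=\Z(X)\vac$.
\end{proposition}

\begin{proof}
Let $\mathcal W$ be the span of the functions $M^{(k)}(\cdot,X)$ on the set of
states. Let $\mathcal W_0$ be the span of those for which $X$ is a hull. By
Lemma~\ref{lem:vanish}, restriction to hulls is injective on $\mathcal W$.
Together with \eqref{eq:hullkernel}, this shows that $\mathcal W_0$ is finite
dimensional.

Since $M^{(k)}$ is symmetric, the rule $[M^{(k)}(\cdot,X),u]=u(X)$ defines a
symmetric bilinear form on $\mathcal W$. An element orthogonal to
$\mathcal W_0$ vanishes on hulls, and hence is zero. So $\mathcal W$ embeds in
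the dual of $\mathcal W_0$, and comparison of dimensions gives
$\mathcal W=\mathcal W_0$.

For each state $X$ we can therefore write
$M^{(k)}(\cdot,X)=\sum_ia_iM^{(k)}(\cdot,A_i)$ with finitely many hulls $A_i$.
Put $v_k(X)=\sum_ia_iv_k(A_i)$. Expanding in both arguments and using
\eqref{eq:hullkernel} gives \eqref{eq:statekernel}. Uniqueness follows because
the vectors of hulls span $V_k$ and the form is nondegenerate. Finally,
$M_s(X,\emptyset)=\Z(X)$ and $v_0(\emptyset)=\vac$.
\end{proof}

\section{The reflection form on the strip}\label{sec:proof}

Let $\mathcal D$ be the span of the variables $F=f(\xi)$, where $\xi$ is an
exploration and $f$ is a bounded measurable function that vanishes unless the
state of $\xi$ belongs to some bounded family.

\begin{proof}[Proof of Theorem~\ref{thm:main}\textup{(i)}]
The space $\mathcal D$ is stable under $\tau_t$, which replaces $(K,r)$ by
$(e^{-t}K,e^{-t}r)$. Take $r_j\uparrow1$, and let $K_j$ be the closed half-disc
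of radius $r_j$. The explorations $(K_j,r_{j+1})$ generate increasing
$\sigma$-fields whose union generates $\F_+$. Each state has finitely many
distinct marked points. Martingale convergence and truncation thus show that
$\mathcal D$ is dense.

For $F=f(\xi)$ as above put
\begin{equation}\label{eq:Psi}
 \Psi_kF=\E\Big[f(\xi)\,\frac{v_k(X)}{\Z(X)}\Big].
\end{equation}
On a bounded family of states of radius at most one, $\Z$ is bounded below.
The vector $v_k(X)$ is determined by finitely many of the pairings
$M^{(k)}(X,A_i)$ with hulls. It is therefore measurable, and bounded on such a
family by Lemma~\ref{lem:sewing}(a). So \eqref{eq:Psi} makes sense.

Let $G=g(\xi')$ be a second variable of this form, and put $s=e^{-t}$. Scale
invariance, Proposition~\ref{prop:factor} and $\Z(sX)=s^{-2Nh}\Z(X)$ give
\[
 (F,\tau_tG)=\iint f(\xi)g(\xi')\,\frac{M_s(X,X')}{\Z(X)\Z(X')}\,
 \nu(\dd\xi)\,\nu'(\dd\xi').
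\]
Since $rr'<1$, Lemma~\ref{lem:sewing}(a) and Cauchy's estimate give
$|M^{(k)}(X,X')|\leq CR^{-k}$ on the support of the integrand, for some $R>1$.
We may integrate \eqref{eq:taylor} term by term. By \eqref{eq:statekernel},
this proves \eqref{eq:main} for such $F$ and $G$, with absolute convergence.

Let $K$ be a smooth hull of radius less than one. Choose smooth hulls
$K_\eps\downarrow K$ whose interiors contain $K$, all contained in
$\{|z|<r\}$ for some $r<1$. The event $E_\eps$ that $K^*$ lies in the interior
of $K_\eps$ has positive probability by Lemma~\ref{lem:soup}. It is determined
by the exploration $(K,r)$. On this event the state has no marked points, and
its hull $A=K^*$ lies between $K$ and $K_\eps$. Hence $g_A\to g_K$ near
infinity, uniformly on $E_\eps$, and
\[
 \Psi_k\big(\ind_{E_\eps}/\PP(E_\eps)\big)\longrightarrow v_k(K).
\]
By Lemma~\ref{lem:hulls}, the vectors \eqref{eq:Psi} span a dense subspace of
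$V_k$. This is all of $V_k$, since the dimension is finite.

It remains to extend $\Psi_k$ linearly. Suppose that $\sum_if_i(\xi_i)=0$
almost surely. Identifying the coefficients of $e^{-kt}$ in \eqref{eq:main}
shows that the sum of the corresponding vectors \eqref{eq:Psi} is orthogonal to
every $\Psi_kG$. That sum is therefore zero. Thus $\Psi_k$ is a well-defined
surjective linear map on $\mathcal D$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}\textup{(ii)}]
If the Shapovalov form is positive, \eqref{eq:main} at $t=0$ gives
$(F,F)\geq0$ on $\mathcal D$. By continuity this holds on $L^2(\F_+)$.

Conversely, assume reflection positivity. Let $F\in\mathcal D$ and
$b_k=\langle\Psi_kF,\Psi_kF\rangle$. With $s=e^{-t}$ and $s'=e^{-t'}$, the kernel
\[
 (\tau_tF,\tau_{t'}F)=\sum_{k\geq0}b_k(ss')^k
\]
is positive definite on $(0,1]$. Apply the same $k$th finite difference in
$s$ and in $s'$, and let the step and then the base point tend to zero. This
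gives $(k!)^2b_k\geq0$. Since $\Psi_k$ is surjective, the Shapovalov form is
positive.

For $0<c\leq1$, the form on $V$ is positive if and only if $c=1$ or
$c=1-6/(m(m+1))$ with $m\geq3$ \cite{FQS,GKO}. As \eqref{eq:c} can be written
$c=1-3(4-\kappa)^2/(2\kappa)$, these are the stated values of $\kappa$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}\textup{(iii)}]
Let $\overline V$ be the Hilbert completion of $V$. By \eqref{eq:main},
$\Psi F=\sum_k\Psi_kF$ belongs to $\overline V$, and
$\|\Psi F\|^2=(F,F)\leq\|F\|_2^2$. Hence $\Psi$ extends to $L^2(\F_+)$ and
induces an isometry on the Osterwalder--Schrader space.

Comparing \eqref{eq:main} for the pairs $(F,\tau_tG)$ and $(F,G)$ gives
$\Psi_k\tau_tG=e^{-kt}\Psi_kG$, that is, $\Psi\tau_t=e^{-tL_0}\Psi$. The range of
the isometry is closed and invariant under this self-adjoint semigroup. It
therefore contains each spectral component $\Psi_kF$, and so equals
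$\overline V$.

By Proposition~\ref{prop:vectors}, the level-zero component of $\Psi F$ is
$\E[F]\vac$. Since $V_1=0$, a centered variable is mapped into the levels
$k\geq2$. For centered $F$ and $G$ this gives
\[
 |(F,\tau_tG)|\leq e^{-2t}\|\Psi F\|\,\|\Psi G\|\leq e^{-2t}\|F\|_2\|G\|_2,
\]
which is \eqref{eq:gap}.
\end{proof}

\section{Extensions to other domains and to the plane}\label{sec:domains}

For a domain invariant under reflection in a line or a circle, define $\F_+$
by the restrictions of the ensemble to relatively compact open subsets of one
half. The reflection form is again \eqref{eq:form}.

\begin{proposition}\label{prop:domains}
Let $D\subsetneq\C$ be simply connected and invariant under reflection in a
line. The nested $\mathrm{CLE}_\kappa$ in $D$, $8/3<\kappa\leq4$, is reflection
positive if and only if $\kappa=4$ or $\kappa=4m/(m+1)$ with $m\geq3$.
\end{proposition}

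\begin{proof}
The domain meets the line. Take the Riemann map onto the unit disc that sends
a point of the line to $0$ and the direction of the line there to the real
direction. By uniqueness it intertwines the reflection with complex
conjugation. The same holds for the strip. There is thus a conformal map from
$D$ onto $S$ that intertwines the reflections and the $\sigma$-fields $\F_+$,
and Theorem~\ref{thm:main}(ii) applies.
\end{proof}

\begin{proposition}\label{prop:plane}
If $\kappa=4$ or $\kappa=4m/(m+1)$ with $m\geq3$, the nested
$\mathrm{CLE}_\kappa$ on the Riemann sphere is reflection positive with respect
to every line and every circle.
\end{proposition}

\begin{proof}
Kemppainen and Werner construct this ensemble as the limit of the nested
ensembles in discs $\{|z|<R\}$. Their coupling shows that the restriction to
any bounded set converges in total variation as $R\to\infty$
\cite[Sections~1 and~3]{KW}. Let $F$ be a bounded function of $\Gamma|_O$, with
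$O$ relatively compact in the upper half-plane. For reflection in the real
line, Proposition~\ref{prop:domains} gives $(F,F)\geq0$ in every large disc, and
the inequality passes to the limit. Such functions are dense in $L^2(\F_+)$.
The other lines and circles follow from M\"obius invariance
\cite[Theorem~1]{KW}.
\end{proof}

\begin{remark}
On the sphere we have proved positivity only, and have not identified the
Hilbert space. The ensembles with non-simple loops, $4<\kappa<8$, are not
treated here, since Lemma~\ref{lem:soup} rests on the loop-soup construction.
\end{remark}

\end{document}
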